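\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On the $L^4$-norm of Hecke Maass forms in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11F55, 11F72; Secondary: 42B20, 58J50}

\keywords{$L^4$-norm, higher rank, Hecke operators, microlocal lift, decoupling}

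\begin{abstract}
Assuming the Riemann Hypothesis and the Ramanujan Conjecture for automorphic $L$-functions, we prove an essentially optimal bound for the $L^4$-norm of Hecke Maass forms with regular spectral parameter on the compact quotients of $\mathrm{SL}_3(\R)/\mathrm{SO}(3)$ that arise from division algebras over $\mathbb{Q}$. No period formula is used.
\end{abstract}

\maketitle

\section{Introduction}

Arithmetic eigenfunctions of high energy are expected to be evenly spread, and their $L^p$-norms measure how far this is true. For congruence hyperbolic surfaces, Iwaniec and Sarnak \cite{IS} conjectured that on compact sets these norms grow more slowly than any power of the eigenvalue. The exponent $p=4$ is special there. Parseval's identity and Watson's triple product formula \cite{Wat} express the fourth moment through central $L$-values, so that the conjectured bound follows from the Lindel\"of Hypothesis. On $\mathrm{GL}(3)$ this route is closed, because invariant trilinear forms are far from unique and there is no such formula. As far as we know, the corresponding bound has remained open even on the standard conjectures about $L$-functions. Here we deduce it from those conjectures for compact quotients.

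Let $\cO$ be a maximal order in a central division algebra of degree $3$ over $\mathbb{Q}$. Its units of reduced norm $1$ form a cocompact lattice $\Gamma$ in $G=\mathrm{SL}_3(\R)$. Let $K=\mathrm{SO}(3)$. A Hecke Maass form is a joint eigenfunction on $\Gamma\backslash G/K$ of the invariant differential operators and of the Hecke operators at the unramified primes. By the Generalized Riemann Hypothesis (GRH) we mean the Riemann Hypothesis for $L(s,\tau)$ and $L(s,\tau\times\tilde\tau)$, for all cuspidal automorphic representations $\tau$ of $\mathrm{PGL}_3$ over $\mathbb{Q}$. By the Generalized Ramanujan Conjecture (GRC) we mean that all such $\tau$ are tempered.

\begin{theorem}\label{main}
Assume the GRH and the GRC, and fix $c>0$. Let $f$ be a Hecke Maass form on $\Gamma\backslash G/K$ with $\|f\|_2=1$. Suppose that its spectral parameter $\nu=(\nu_1,\nu_2,\nu_3)\in\R^3$ has length $T\ge 2$ and satisfies
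\begin{align}
\label{regular} \nu_1-\nu_2\ge cT,\qquad \nu_2-\nu_3\ge cT.
\end{align}
Then for every $\epsilon>0$ we have
\begin{align}
\label{l4} \int_{\Gamma\backslash G/K}|f|^4\ll_{\Gamma,c,\epsilon}T^{\epsilon}.
\end{align}
\end{theorem}

\noindent By H\"older's inequality this is best possible apart from the $\epsilon$. Bernstein's inequality (see section \ref{sphsec}) turns it into the bound
\begin{align}
\label{sup} \|f\|_\infty\ll T^{\frac54+\epsilon},
\end{align}
under the same hypotheses. The two conjectures enter only through the sums over primes (\ref{cancel}) and (\ref{lower}). Compactness is used to exclude Eisenstein series, for which (\ref{cancel}) fails, and we do not treat $\mathrm{SL}_3(\mathbb{Z})$ or parameters near the walls of the Weyl chamber.

Without Hecke operators, the known bounds are Sarnak's $\|f\|_\infty\ll T^{3/2}$ \cite{Sar} and, under (\ref{regular}), Marshall's $\|f\|_4\ll T^{3/8}$ \cite{MarLp}; see also Harris, Hou and Huang \cite{HHH}. Amplification has given small power savings in higher rank, for sup-norms \cite{BM, HNRR, MarSup} and for restrictions to maximal flats \cite{MarFlat}. Much more is known in rank one. Humphries and Khan \cite{HK} proved $\|f\|_4\ll T^{3/152+\epsilon}$ for arithmetic surfaces by way of the triple product formula. On the modular surface Ki \cite{Ki} obtained $\|f\|_4\ll T^\epsilon$ from the Fourier expansion, and an asymptotic formula is given in \cite{RWC}. Neither tool is available on $\Gamma\backslash G/K$.

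The proof goes through a microlocal lift of $f$, in the sense of Silberman and Venkatesh \cite{SV1} and Nelson and Venkatesh \cite{NV}. This is a Hecke eigenfunction $F$ on $\Gamma\backslash G$ whose values are the coefficients of $f$ in a decomposition into wave packets. Each packet lives within $T^{-1/2}$ of a piece of a maximal flat. We show that
\begin{align}
\label{shape} \|F\|_3\ll T^\epsilon\qquad\text{and}\qquad \|f\|_4\ll T^{\epsilon}\|F\|_3.
\end{align}
The first bound is the arithmetic one. As in the work of Bourgain and Lindenstrauss \cite{BL} and Silberman and Venkatesh \cite{SV2}, it starts from the fact that a Hecke eigenfunction cannot be large at a point without having mass at its Hecke neighbours. Instead of counting Hecke returns, we expand $|F|$ spectrally and use cancellation in the Hecke eigenvalues of all the forms that occur.

The second bound in (\ref{shape}) is unconditional and holds for any cocompact lattice. It is a relative of the Kakeya--Nikodym estimates of Bourgain \cite{Bou} and Sogge \cite{Sog}, a microlocal version of which was combined with amplification on surfaces by Hou and Huang \cite{HH}. Its proof uses $L^4$-orthogonality as in C\'ordoba \cite{Cor}, a Whitney decomposition as in Tao, Vargas and Vega \cite{TVV}, the decoupling theorem of Bourgain and Demeter \cite{BD}, and the separation of high and low frequencies of Guth, Solomon and Wang \cite{GSW}. A feature of rank two is that two flats through a point can make a large angle and still nearly share a singular geodesic. Their relative position must therefore be measured by two parameters, and there is no power of $T$ to spare.

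\section{Reduction to the microlocal lift}\label{redsec}

\noindent{\bf Convention}. We fix a small $\epsilon>0$, take $T$ large, and put
\begin{align*}
\delta=T^{-\frac12},\qquad Q=T^\epsilon.
\end{align*}
Implied constants may depend on $\Gamma$, $c$, $\epsilon$ and on the order of any derivative being estimated. We write $A\lesssim B$ if $A\ll Q^{C}B$ for an absolute constant $C$. A quantity is negligible if it can be made $O(T^{-A})$ for any prescribed $A$. The letter $J$ denotes an integer that is large enough in terms of $\epsilon$ and $A$.

Let $X=\Gamma\backslash G$. Both $X$ and $K$ carry their invariant probability measures. Write $\fg=\fa\oplus\fm$ for the Lie algebra of $G$, where $\fa$ consists of the diagonal matrices and $\fm$ of the matrices with zero diagonal. Let $\langle Y,Z\rangle=\operatorname{tr}(YZ)$, let $|\cdot|$ be the Frobenius norm, and regard $\nu$ as an element of $\fa$. Right translation of functions on $X$ or on $G$ is denoted by $\pi(g)$, and its derivative by $\phi\mapsto Z\phi$ for $Z\in\fg$. Let $P=\int_K\pi(k)\,dk$.

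Fix a smooth function $\chi\ge0$ on $\fm\times\fa$, with integral $1$ and with support in a sufficiently small neighbourhood of the origin. Define
\begin{align}
\label{edef} E=E_\chi=\delta^{-6}\int_{\fm}\int_{\fa}\chi(Y/\delta,H)\,e^{-i\langle\nu,H\rangle}\,\pi(e^Ye^H)\,dH\,dY.
\end{align}
This operator has norm at most $1$ on every $L^p$.

The translates of $f$ span a copy of the irreducible unitary spherical principal series with parameter $\nu$. In the induced model the norm is that of $L^2(K)$, and $f$ corresponds to the function
\begin{align*}
f_0(ne^Hk)=e^{\langle\rho_0+i\nu,H\rangle},
\end{align*}
where $n$ is upper unitriangular and $\rho_0=\diag(1,0,-1)$. Thus $E^*f$ corresponds to
\begin{align*}
k\mapsto\delta^{-6}\int_\fm\int_\fa\chi(Y/\delta,H)\,e^{-\langle\rho_0,H\rangle}f_0(e^Hke^{-H}e^{-Y})\,dH\,dY.
\end{align*}
The differential of the Iwasawa projection $ne^Hk\mapsto H$ at the identity vanishes on $\fm$. Hence $f_0(e^{Y_1}e^{Y_2})=1+O(T|Y_1|^2+T|Y_2|^2)$ for $Y_1,Y_2\in\fm$ of size at most $\delta$. The function above therefore has real part $\gg1$ when $k$ is within a small multiple of $\delta$ of the identity, and so
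\begin{align*}
\|E^*f\|_2\gg\delta^{\frac32}.
\end{align*}
We define the microlocal lift to be $F=E^*f/\|E^*f\|_2$. The $K$-fixed vectors of the representation are the multiples of $f$, so $PEF=\langle EF,f\rangle f=\|E^*f\|_2\,f$. It follows that
\begin{align*}
\|f\|_4\ll\delta^{-\frac32}\|PEF\|_4.
\end{align*}
Theorem \ref{main} is now a consequence of the next two statements.

\begin{lemma}\label{l3lem}
On the GRH and the GRC, we have $\|F\|_3^3\ll(\log T)^5$.
\end{lemma}

\begin{proposition}\label{prop}
Suppose that $\nu$ satisfies (\ref{regular}). Unconditionally, for every $\phi\in L^3(X)$ we have
\begin{align*}
\|PE\phi\|_4\lesssim\delta^{\frac32}\|\phi\|_3.
\end{align*}
\end{proposition}

\section{Preliminaries}

\subsection{Hecke eigenvalues at primes}

All sums over $p$ are restricted to unramified primes. Let $\cO(p)$ be the set of elements of $\cO$ of reduced norm $p$, and for a function $\phi$ on $X$ let
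\begin{align*}
T_p\phi(g)=\frac1p\sum_{\alpha\in\Gamma\backslash\cO(p)}\phi(p^{-\frac13}\alpha g).
\end{align*}
The sum has $p^2+p+1$ terms, and $T_p$ commutes with $\pi(G)$.

By strong approximation, $L^2(X)$ is the space of $\widehat{\cO}^\times$-fixed vectors in the automorphic spectrum, with trivial central character, of the multiplicative group of our division algebra. The only one-dimensional constituent with such a vector is the trivial one. By the Jacquet--Langlands correspondence \cite{Bad}, every other constituent transfers to a discrete automorphic representation $\tau$ of $\mathrm{PGL}_3$ that is not one-dimensional. Since $3$ is prime, $\tau$ is cuspidal \cite{MW}. At the ramified primes it is an unramified twist of the Steinberg representation, so its conductor is bounded. After replacing $\tau$ by $\tilde\tau$ if necessary, $T_p$ acts by the $p$-th Dirichlet coefficient $\lambda_\tau(p)$ of $L(s,\tau)$.

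Let $\Delta_X=-\sum Z_l^2$, where $Z_l$ runs over an orthonormal basis of $\fg$. The orthogonal complement of the constants in $L^2(X)$ has an orthonormal basis $\{\phi_j\}$ such that $\Delta_X\phi_j=t_j^2\phi_j$ with $t_j\ge0$, and such that $\phi_j$ belongs to a single constituent, with transfer $\tau_j$. By elliptic regularity, a central element of degree $d$ in the enveloping algebra acts on $\phi_j$ by a scalar that is $O((1+t_j)^d)$. Hence the analytic conductor of $\tau_j$ is $O((1+t_j)^3)$.

On the GRH and the GRC, the prime number theorem \cite[Theorem 5.15]{IK} for $L(s,\tau_j)$ gives
\begin{align}
\label{cancel} \sum_{p\le x}\lambda_{\tau_j}(p)\log p\ll x^{\frac12}\log^2\big(x(1+t_j)\big)
\end{align}
for $x\ge2$. Let $\lambda_f(p)$ be the eigenvalue of $T_p$ on $f$. The same theorem for the Rankin--Selberg $L$-function gives $\sum_{p\le x}|\lambda_f(p)|^2\log p=x+O(x^{1/2}\log^2(xT))$. As $|\lambda_f(p)|\le3$, we get
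\begin{align}
\label{lower} \sum_{p\le x}|\lambda_f(p)|\log p\ge\frac x4\qquad\text{for }x\ge(\log T)^5.
\end{align}

\subsection{Spherical analysis}\label{sphsec}

We refer to \cite{Hel} for the following facts. For $\mu\in\fa$ let $\varphi_\mu$ be the spherical function on $G$. Let $\cD$ be the operator on $L^2(G/K)$ with spectral multiplier $|\mu|$, so that $\cD^2$ is the Laplacian up to an additive constant. If $\phi\in L^2(G/K)$, then by the Plancherel theorem
\begin{align}
\label{planch} \langle\pi(g)\phi,\phi\rangle=\int_\fa\varphi_\mu(g)\,d\mathbf{m}_\phi(\mu),
\end{align}
where $\mathbf{m}_\phi$ is the spectral measure of $\phi$, of total mass $\|\phi\|_2^2$.

Let $m$ be a fixed even Schwartz function with compactly supported Fourier transform, and let $B\ge1$. By the Paley--Wiener theorem and the inversion formula, $m(\cD/B)$ is convolution with a bi-$K$-invariant kernel. This kernel is supported within $O(1/B)$ of $K$, and its derivatives of order $n\ge 0$ are $O(B^{5+n})$. Take $m\ge1$ on $[0,2]$ and apply H\"older's inequality. We obtain Bernstein's inequality: if $\phi\in L^2(G/K)$ has spectrum in $\cD\le2B$, then its derivatives of order $n$ are $O(B^{5/2+n}\|\phi\|_2)$. In the same way we obtain $\|f\|_\infty\ll T^{5/4}\|f\|_4$, which gives (\ref{sup}).

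We need the average of a spherical function over a flat, uniformly in $\mu$ up to the walls.

\begin{lemma}\label{flatlem}
Fix $\omega\in C_c^\infty(\fa)$. For $\mu\in\fa$ and $0<\ell\le1$, we have
\begin{align*}
\int_\fa\omega(H)\varphi_\mu(e^{\ell H})\,dH\ll\frac{\log(2+\ell|\mu|)}{(1+\ell|\mu|)^2}.
\end{align*}
\end{lemma}

\begin{proof}
Duistermaat \cite{Dui} proved that there is an analytic function $b$ on the traceless symmetric matrices, independent of $\mu$, such that
\begin{align*}
\varphi_\mu(e^H)=\int_Ke^{i\langle k\mu k^{-1},H\rangle}\,b(k^{-1}Hk)\,dk.
\end{align*}
After integration by parts in $H$, our integral is $\ll\int_K(1+\ell|\diag(k\mu k^{-1})|)^{-3}dk$. So it is enough to show, for $|\mu|=1$ and small $s>0$, that the set of $k$ with $|\diag(k\mu k^{-1})|\le s$ has measure $O(s^2\log(1/s))$.

We may suppose $\mu_1\ge\mu_2\ge\mu_3$, so that $\mu_1\asymp-\mu_3\asymp1$. Let $q(y)=\sum\mu_jy_j^2$, and let $y,y'$ be the first two rows of $k$. We require $|q(y)|\le s$ and $|q(y')|\le s$. The restriction of $q$ to $y^\perp$ has characteristic polynomial $\sum_iy_i^2\prod_{j\ne i}(z-\mu_j)$, and its eigenvalues are $-\frac12q(y)\pm r(y)$ for some $r(y)\ge0$. Setting $z=\mu_2$ gives
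\begin{align*}
r(y)^2=\big(\mu_2+\tfrac12q(y)\big)^2+(\mu_1-\mu_2)(\mu_2-\mu_3)y_2^2.
\end{align*}
Either $|\mu_2|\gg1$ or both gaps are $\gg1$, so $r(y)\gg|y_2|$ whenever $|q(y)|\le s$. Given $y$, we have $q(y')=-\frac12q(y)+r(y)\cos\alpha$ with $\alpha$ uniformly distributed. The measure in question is therefore
\begin{align*}
\ll\int_{\substack{y\in S^2\\|q(y)|\le s}}\min\Big(1,\frac s{|y_2|}\Big)\,dy.
\end{align*}
When $|y_2|$ is less than a small constant, $q$ has uniformly simple zeros on the circle of latitude $y_2$, and $|q|\le s$ on a set of length $O(s)$. This range contributes $O(s^2\log(1/s))$. In the remaining range the integrand is $O(s)$. The area of $\{y\in S^2:|q(y)|\le s\}$ is at most a constant times the volume of $\{y\in\R^3:|y|\le1,\ |q(y)|\le s\}$. That volume is $O(s\log(1/s))$, as we see by fixing $y_2$ and factoring the indefinite form $\mu_1y_1^2+\mu_3y_3^2$.
\end{proof}

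\subsection{Decoupling}

The theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD} contains the following statement. Divide a bounded piece of a parabola in $\R^2$, or of an elliptic paraboloid in $\R^3$, into caps of diameter $1/Q$. For each cap $\kappa$ let $g_\kappa$ have Fourier support within $O(Q^{-2})$ of $\kappa$. Then
\begin{align}
\label{bd} \Big\|\sum_\kappa g_\kappa\Big\|_4\ll_{\epsilon} Q^{\epsilon}\Big(\sum_\kappa\|g_\kappa\|_4^2\Big)^{\frac12}.
\end{align}

\begin{lemma}\label{bdlem}
Let $b_1,b_2,b_3\asymp1$ be positive. Then (\ref{bd}) also holds for the manifold
\begin{align*}
\{(x_1,\ x_2,\ x_3,\ b_1x_1^2+b_3x_3^2,\ b_2x_2^2+b_3x_3^2):|x|\ll1\}\subset\R^5,
\end{align*}
with caps lying over cubes of side $1/Q$.
\end{lemma}

\begin{proof}
By Fubini's theorem and Minkowski's inequality, (\ref{bd}) extends to cylinders. Apply it to the paraboloid formed by the first, third and fourth coordinates. On each resulting piece $x_3$ is constant up to $O(1/Q)$, so $x_3^2$ is an affine function of $x_3$ up to $O(Q^{-2})$. After an affine change of variables the second and fifth coordinates lie within $O(Q^{-2})$ of a parabola, and we apply (\ref{bd}) again.
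\end{proof}

\subsection{The relative position of two flats}

Let $E_j$ be the diagonal matrix with $1$ in the $j$-th place and $0$ elsewhere. For $h\in K$ put
\begin{align*}
d_j(h)=|hE_jh^{-1}-E_j|=\big(2-2h_{jj}^2\big)^{\frac12}.
\end{align*}
This vanishes when the flats $e^\fa K$ and $he^\fa K$ share the singular geodesic with direction $E_j-\frac13I$, with $h$ fixing that direction. For $h=e^x$ near the identity, with $x=(x_{ij})$ antisymmetric, we have
\begin{align}
\label{dj} d_j(h)\asymp\max_{i\ne j}|x_{ij}|.
\end{align}
For such $h$ the matrix
\begin{align*}
\zeta(h)=T^{-1}(\nu+h\nu h^{-1})
\end{align*}
has eigenvalues $z_1(h)>z_2(h)>z_3(h)$, and their gaps are $\gg1$ by (\ref{regular}).

\begin{lemma}\label{eiglem}
Put $s_{ij}=x_{ij}^2$. There are functions $c_{ij}$ of $s=(s_{12},s_{13},s_{23})$, analytic near $0$ uniformly in $\nu$, such that
\begin{align*}
z_j(e^x)=\frac{2\nu_j}T+\sum_{i\ne j}c_{ij}(s)s_{ij},\qquad c_{ij}(0)=\frac{\nu_i-\nu_j}{2T}.
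\end{align*}
\end{lemma}

\begin{proof}
The function $z_j(e^x)$ is jointly analytic in $x$ and $\nu/T$. Conjugation by diagonal sign matrices shows that it is unchanged when two of $x_{12},x_{13},x_{23}$ change sign. It is also unchanged under $x\mapsto-x$, because $\zeta(h^{-1})=h^{-1}\zeta(h)h$. So it is an analytic function of $s$. It equals $2\nu_j/T$ when $s_{ij}=0$ for both $i\ne j$, which gives the stated form. If $h$ is a rotation through $t$ in the $(i,j)$-plane, then $Tz_j(h)=\nu_i+\nu_j+(\nu_j-\nu_i)\cos t$, and this gives $c_{ij}(0)$.
\end{proof}

\section{Proof of Lemma \ref{l3lem}}

The function $F$ has the same Hecke eigenvalues as $f$. It is an integral of bounded translates of $f$ against a measure of total variation $O(T^{3/4})$. Hence $\|F\|_\infty$ and $\|ZF\|_2$, for $|Z|\le1$, are $T^{O(1)}$.

Write $|F|=\beta_0+F_0$, where $\beta_0=\|F\|_1\le1$ and $F_0=\sum_j\beta_j\phi_j$. Taking absolute values does not increase the $L^2$-norm of the gradient, so
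\begin{align}
\label{sob} \sum_j|\beta_j|^2\le1,\qquad\sum_jt_j^2|\beta_j|^2\le T^{O(1)}.
\end{align}
For $x\ge(\log T)^5$ let $\cT=x^{-1}\sum_{p\le x}(\log p)T_p$. By the triangle inequality, $|\lambda_f(p)||F|\le T_p|F|$ at every point. Summing this over $p$, and using (\ref{lower}) and $T_p1\le2p$, we get
\begin{align*}
|F|\le4\cT|F|\le C_0x+4|\cT F_0|
\end{align*}
for an absolute constant $C_0$. Thus $|F|\le8|\cT F_0|$ wherever $|F|>2C_0x$. By (\ref{cancel}) and (\ref{sob}),
\begin{align*}
\int_{|F|>2C_0x}|F|^2\ll\|\cT F_0\|_2^2\ll\frac1x\sum_j|\beta_j|^2\log^4\big(x(1+t_j)\big)\ll\frac{\log^4(xT)}x.
\end{align*}
Therefore
\begin{align*}
\|F\|_3^3=\int_0^{\|F\|_\infty}\Big(\int_{|F|>t}|F|^2\Big)dt\ll(\log T)^5+\int_1^{T^{O(1)}}\frac{\log^4(xT)}x\,dx\ll(\log T)^5.
\end{align*}

\section{Proof of Proposition \ref{prop}: Localization}

From now on the lattice plays no role. Take a compact subset of $G$ that surjects onto $X$. The values of $PE\phi$ there depend only on the values of $\phi$ on a larger fixed compact set. So we may suppose that $\phi$ is a function on $G$ with support in a fixed compact set and with $\|\phi\|_3=1$, and take all norms on $G$.

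The part of $\phi$ where $|\phi|>T^{10}$ has $L^1$-norm at most $T^{-20}$. It can be discarded, as the kernel of $E$ is $O(T^3)$. We split the rest into the part where $|\phi|\le1$ and $O(\log T)$ parts where $|\phi|$ lies in a dyadic interval. Replace $\phi$ by one of these parts and put $u=E\phi$. For some $1\le\Lambda\ll T^{10}$ we then have
\begin{align}
\label{unorm} \|u\|_2^2\ll\Lambda^{-1},\qquad\|u\|_4^4\ll\Lambda,
\end{align}
and we must show that $\|Pu\|_4\lesssim\delta^{3/2}$.

For $k\in K$ and for a bounded function $a$ on $K$, write
\begin{align*}
u_k=\pi(k)u,\qquad u_a=\int_Ka(k)u_k\,dk,\qquad\xi_k=k\nu k^{-1},\qquad\fa_k=k\fa k^{-1}.
\end{align*}
All the $u_k$ are supported in a fixed compact set $\Omega$. The next lemma says that $u_k$ oscillates with frequency $\xi_k$, with much less uncertainty along $\fa_k$ than in other directions.

\begin{lemma}\label{loclem}
For $k\in K$ and $Z_1,\dots,Z_n\in\fg$, we have
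\begin{align*}
\Big\|\prod_{l=1}^n\big(Z_l-i\langle\xi_k,Z_l\rangle\big)u_k\Big\|_\infty\ll T^3\prod_{l=1}^n\big(|Z_l|+\delta^{-1}\dist(Z_l,\fa_k)\big).
\end{align*}
\end{lemma}

\begin{proof}
By conjugation we may take $k=1$. In the coordinates $g=e^Ye^H$, consider the vector field generated by $g\mapsto e^{tZ}g$, where $|Z|\le 1$. For $Z\in\fa$ its components are $[Z,Y]$ and $Z$. For $Z\in\fm$ its components are smooth functions of $Y$, and the $\fa$-component vanishes at $Y=0$. Now integrate by parts in (\ref{edef}), and use $|Y|\ll\delta$ and $T\delta^2=1$. We find that
\begin{align*}
(Z-i\langle\nu,Z\rangle)E_\chi\quad(Z\in\fa)\qquad\text{and}\qquad\delta ZE_\chi\quad(Z\in\fm)
\end{align*}
both have the form $E_{\chi'}$. Here $\chi'$ is supported in the support of $\chi$, and its derivatives are bounded uniformly in $T$. We may iterate this, and $\|E_{\chi'}\phi\|_\infty\ll\delta^{-6}\|\phi\|_1\ll T^3$.
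\end{proof}

We use the lemma together with the identity $\int_G(Z-i\alpha)^n\Phi=(-i\alpha)^n\int_G\Phi$, valid for smooth $\Phi$ of compact support. It shows that $\langle u_{k_1}u_{k_2},u_{k_3}u_{k_4}\rangle$ is negligible unless
\begin{align}
\label{reson} |\langle\xi_{k_1}+\xi_{k_2}-\xi_{k_3}-\xi_{k_4},Z\rangle|\le Q\Big(1+\delta^{-1}\max_l\dist(Z,\fa_{k_l})\Big)\quad\text{for all }|Z|\le1.
\end{align}

\begin{lemma}\label{declem}
Let $\delta\le\sigma\le1$, and let $|a|\le1$ be supported in a ball of radius $\sigma$ in $K$. For $p=2$ and $p=4$ we have, up to a negligible error,
\begin{align*}
\|u_a\|_p\lesssim(\sigma\delta)^{\frac32}\|u\|_p.
\end{align*}
\end{lemma}

\begin{proof}
As above, $\langle u_k,u_{k'}\rangle$ is negligible unless $|\xi_k-\xi_{k'}|\le Q/\delta$. Given $k$, this confines $k'$ to a set of measure $O(Q^3\delta^3)$, by (\ref{regular}). The case $p=2$ follows.

For $p=4$ we apply Euclidean decoupling one small step at a time, as is done for variable coefficients in \cite{BHS}. Let $M(r)$ be the supremum of $\|u_a\|_4$ over all $|a|\le1$ supported in a ball of radius $r$. We claim that, up to a negligible error,
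\begin{align}
\label{step} M(r)\ll Q^{\frac32+\epsilon}M(r/Q)\qquad\text{for }Q^3\delta\le r\le Q^{-2}.
\end{align}
Trivially $M(\sigma)\ll Q^6M(\sigma/Q^2)$ and $M(r)\ll r^3\|u\|_4$. Using (\ref{step}) at most $1/\epsilon$ times between these two bounds proves the lemma.

To prove (\ref{step}) we may centre the ball at the identity and write $k=e^{rx}$ with $|x|\ll1$. Then
\begin{align*}
(\xi_k)_{ij}&=r(\nu_j-\nu_i)x_{ij}+O(Tr^2)\qquad(i\ne j),\\
(\xi_k)_{jj}&=\nu_j+r^2\sum_{i\ne j}(\nu_i-\nu_j)x_{ij}^2+O(Tr^3).
\end{align*}
Rescale the entries of $\xi_k-\nu$ in positions $12$, $23$, $13$, $11$ and $33$. This gives a point $q(k)\in\R^5$ within $O(r)=O(Q^{-2})$ of the point of the manifold of Lemma \ref{bdlem} that lies over $(x_{12},x_{23},x_{13})$, where $(b_1,b_2,b_3)=T^{-1}(\nu_1-\nu_2,\nu_2-\nu_3,\nu_1-\nu_3)$. Dually, there is a linear map $t\mapsto Y=Y(t)$ from $\R^5$ to the traceless symmetric matrices with $\langle\xi_k-\nu,Y\rangle=q(k)\cdot t$. The diagonal entries of $Y$ are $O(|t|/(Tr^2))$ and the others are $O(|t|/(Tr))$. Hence
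\begin{align*}
|Y|+\delta^{-1}\dist(Y,\fa_k)\ll|t|\delta/r\le|t|Q^{-3}.
\end{align*}
By Taylor's theorem and Lemma \ref{loclem},
\begin{align}
\label{taylor} e^{-i\langle\nu,Y\rangle}\pi(e^Y)u_k=e^{iq(k)\cdot t}\sum_{n<J}\frac{(Y-i\langle\xi_k,Y\rangle)^nu_k}{n!}+O\big(T^3(|t|Q^{-3})^J\big),
\end{align}
with the error measured in $L^4(G)$.

Fix a Schwartz function $w_0$ on $\R^5$ with $\|w_0\|_4=1$ and Fourier support in the unit ball, and let $w_Q(t)=Q^{-5/2}w_0(t/Q^2)$. By invariance of Haar measure,
\begin{align}
\label{unfold} \|u_a\|_4=\big\|w_Q(t)\,e^{-i\langle\nu,Y(t)\rangle}\,u_a(ge^{Y(t)})\big\|_{L^4(G\times\R^5)}.
\end{align}
Insert (\ref{taylor}). The error is $O(T^3Q^{-J})$, which is negligible. The sum over $n$ is a polynomial in $t$. So for each $g$, the contribution of a given $k$ has Fourier transform in $t$ supported within $Q^{-2}$ of $q(k)$. Divide the range of $x$ into $O(Q^3)$ cubes of side $1/Q$ and apply Lemma \ref{bdlem} for each $g$. Then integrate over $g$ by Minkowski's inequality, and use (\ref{taylor}) and (\ref{unfold}) backwards for each cube. This gives (\ref{step}).
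\end{proof}

\section{Proof of Proposition \ref{prop}: Pairs of flats}

Fix a small $c_0>0$, depending on $c$ and $\Omega$. Let $a_0$ be a fixed smooth function on $K$ with integral $1$, supported within $c_0$ of the identity. Since $Pu=Pu_{a_0}$, it is enough to show that $\|u_{a_0}^2\|_2^2\lesssim\delta^6$.

Take a smooth dyadic partition of unity $\{\beta_D\}$ on $[0,\infty)$, indexed by $D=2^nQ\delta$ with $n\ge0$. Here $\beta_D$ is supported on $[D/2,2D]$, except that $\beta_{Q\delta}$ is supported on $[0,2Q\delta]$ and equals $1$ near $0$. Then $u_{a_0}^2$ is a sum of $O(\log^3T)$ functions
\begin{align*}
S=\int_K\int_Ka(k,k')u_ku_{k'}\,dk\,dk',\qquad a(k,k')=a_0(k)a_0(k')\prod_{j=1}^3\beta_{D_j}\big(d_j(k^{-1}k')\big),
\end{align*}
with $D_j\ll c_0$. We fix one of them. Our goal is
\begin{align}
\label{goal} \|S\|_2^2\lesssim\delta^6.
\end{align}
Let $\cC$ be the set of $k^{-1}k'$ with $a(k,k')\ne0$, and put
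\begin{align}
\label{sigma} \theta=\max_jD_j,\qquad\eta=\min_jD_j,\qquad\sigma=\max\Big(\delta,\ \min\Big(\frac\eta Q,\frac1{\theta\Lambda}\Big)\Big).
\end{align}
Note that $\delta\le\sigma\le\eta/Q$. For $h\in\cC$ we have $d_j(h)+Q\delta\asymp D_j$. By (\ref{dj}), the measure of $\cC$ is $O(\theta\eta^2)$.

We now group the $u_k$ into blocks of radius $\sigma$. Fix a real smooth function $\psi_0$ on the unit ball of the Lie algebra of $K$, with integral $1$ and with vanishing moments of orders $1$ to $J$. Let $\psi(k)\,dk$ be the image of $\psi_0(x)\,dx$ under $x\mapsto e^{\sigma x}$, and put
\begin{align*}
v=u_\psi,\qquad v_k=\pi(k)v,\qquad\rho=(\sigma/\delta)^3|v|^2.
\end{align*}
The derivatives of order $n$ of $a(k,k')$ are $O(\eta^{-n})$, and $\sigma\le\eta/Q$. So by Taylor's theorem, replacing $u_ku_{k'}$ by $v_kv_{k'}$ changes $S$ negligibly. As $|\psi|\ll\sigma^{-3}$, Lemma \ref{declem} and (\ref{unorm}) give
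\begin{align}
\label{rhonorm} \|\rho\|_1\lesssim\Lambda^{-1},\qquad\|\rho\|_2^2\lesssim\Lambda.
\end{align}
Define
\begin{align*}
I=\int_{\cC}\int_G\rho(g)\rho(gh)\,dg\,dh.
\end{align*}

\begin{lemma}\label{orthlem}
Up to a negligible error, $\|S\|_2^2\lesssim\delta^6\,\dfrac\eta\sigma\,I$.
\end{lemma}

\begin{proof}
Let $k,k'\in K$ and $h,h'\in\cC$. We first show that $\langle v_kv_{kh},v_{k'}v_{k'h'}\rangle$ is negligible unless
\begin{align}
\label{related} |k\zeta(h)k^{-1}-k'\zeta(h')k'^{-1}|\ll Q\sigma\qquad\text{and}\qquad|z_j(h)-z_j(h')|\ll Q\sigma D_j\ \text{ for all }j.
\end{align}
If it is not negligible, then (\ref{reson}) holds for some $k_1,k_2,k_3,k_4$ within $O(\sigma)$ of $k,kh,k',k'h'$ respectively. Put $h_1=k_1^{-1}k_2$ and $h_3=k_3^{-1}k_4$, so that $d_j(h_1),d_j(h_3)\ll D_j$. Also put
\begin{align*}
\zeta_1=T^{-1}(\xi_{k_1}+\xi_{k_2})=k_1\zeta(h_1)k_1^{-1},\qquad\zeta_3=T^{-1}(\xi_{k_3}+\xi_{k_4})=k_3\zeta(h_3)k_3^{-1}.
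\end{align*}
By (\ref{reson}) we have $|\zeta_1-\zeta_3|\ll Q\delta$, which gives the first condition in (\ref{related}).

Let $\Pi_1$ and $\Pi_3$ be the orthogonal projections onto the $j$-th eigenlines of $\zeta_1$ and $\zeta_3$. The eigenvalues are well separated, so $|\Pi_1-\Pi_3|\ll Q\delta\le D_j$. The $j$-th standard basis vector is an eigenvector of $\zeta(h_1)$ up to an error $O(D_j)$, with eigenvalue $2\nu_j/T$. Hence $\Pi_1$ is within $O(D_j)$ of $k_1E_jk_1^{-1}$, and so also of $k_2E_jk_2^{-1}$. The same holds for $\Pi_3$ with $k_3$ and $k_4$. Thus the traceless part $Z$ of $\Pi_1$ is within $O(D_j)$ of all four spaces $\fa_{k_l}$. For this $Z$, (\ref{reson}) gives
\begin{align*}
|\langle\zeta_1-\zeta_3,\Pi_1\rangle|\ll Q\delta D_j.
\end{align*}
Now $\langle\zeta_1,\Pi_1\rangle=z_j(h_1)$ and $\langle\zeta_3,\Pi_1\rangle=z_j(h_3)+O(Q^2\delta^2)$. Hence $|z_j(h_1)-z_j(h_3)|\ll Q\delta D_j$. By Lemma \ref{eiglem}, the gradient of $z_j$ is $O(D_j)$ within $O(\sigma)$ of $\cC$. The second condition in (\ref{related}) follows.

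Next we fix $(k,h)$ and show that the pairs $(k',h')$ satisfying (\ref{related}) form a set of measure $\lesssim\sigma^5\eta$. Write $h'=e^x$. We may restrict to one of the six regions $|x_{ij}|\ge|x_{il}|\ge|x_{jl}|$, where $\{i,j,l\}=\{1,2,3\}$. There (\ref{dj}) gives
\begin{align}
\label{sizes} |x_{ij}|+Q\delta\asymp D_j\asymp\theta,\qquad|x_{il}|+Q\delta\asymp D_l\asymp\eta,\qquad|x_{jl}|\ll\eta.
\end{align}
Fix $x_{jl}$, and let $\Delta_1$ and $\Delta_2$ be the differences in $s_{ij}$ and $s_{il}$ between two solutions. Applying Lemma \ref{eiglem} to $z_j$ and $z_l$, we get
\begin{align*}
|\Delta_1|\ll Q\sigma\theta+\theta^2|\Delta_2|,\qquad|\Delta_2|\ll Q\sigma\eta+\eta^2|\Delta_1|.
\end{align*}
Since $\theta\ll c_0$ is small, it follows that $\Delta_1\ll Q\sigma\theta$ and $\Delta_2\ll Q\sigma\eta$. By (\ref{sizes}) and $\delta\le\sigma$, both $|x_{ij}|$ and $|x_{il}|$ are determined up to $O(Q\sigma)$. So $h'$ lies in a set of measure $\lesssim\sigma^2\eta$. Given $h'$, the first condition in (\ref{related}) confines $k'$ to a set of measure $\lesssim\sigma^3$, because the eigenvalues of $\zeta(h')$ are well separated.

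The relation (\ref{related}) is symmetric. So by Schur's test, up to a negligible error,
\begin{align*}
\|S\|_2^2\lesssim\sigma^5\eta\int_\cC\|vv_h\|_2^2\,dh=\sigma^5\eta\,(\delta/\sigma)^6I.
\end{align*}
\end{proof}

By the Cauchy--Schwarz inequality and (\ref{rhonorm}), we have
\begin{align}
\label{itriv} I\lesssim\theta\eta^2\Lambda.
\end{align}
In the remaining sections we prove that
\begin{align}
\label{ibound} I\lesssim\frac1{\sigma\theta\eta\Lambda^2}+\sigma^2\Lambda,\quad\text{where the second term is absent if }\sigma=\delta.
\end{align}
Let us check that these two bounds give $(\eta/\sigma)I\lesssim1$, and hence (\ref{goal}). If $\eta/Q\le1/(\theta\Lambda)$, then $\sigma=\eta/Q$, and (\ref{itriv}) gives $(\eta/\sigma)I\lesssim\theta\eta^2\Lambda\le Q\eta$. Otherwise $\sigma=\max(\delta,1/(\theta\Lambda))$. The first term of (\ref{ibound}) then contributes $1/(\sigma^2\theta\Lambda^2)\le\theta$. The second is present only when $\sigma=1/(\theta\Lambda)$, and it contributes $\eta\sigma\Lambda=\eta/\theta\le1$.

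\section{Proof of Proposition \ref{prop}: Averaging along flats}

The function $\rho$ need not be even approximately invariant under $e^\fa$. However, its component at frequency $R$ is essentially constant along $e^\fa$ for a distance $1/(R\sigma)$. We state this in dual form. Fix a real smooth function $\omega$ on the unit ball of $\fa$, with integral $1$ and with vanishing moments of orders $1$ to $J$. For $R\ge1/\sigma$ let
\begin{align*}
\cA_R=\int_\fa\omega(H)\,\pi(e^{\ell H})\,dH,\qquad\ell=\frac1{Q^3R\sigma}.
\end{align*}

\begin{lemma}\label{avglem}
Let $R\ge1/\sigma$. Let $\Psi$ be a smooth function on $G$ whose derivatives of each order $n\ge 0$ are $O(T^CR^n)$ on compact sets, with $C$ independent of $n$. Then $\int_G\rho\,(\Psi-\cA_R\Psi)$ is negligible.
\end{lemma}

\begin{proof}
It is enough to prove this with $u_k\overline{u_{k'}}$ in place of $\rho$, where $k$ and $k'$ are within $O(\sigma)$ of the identity. Let $r\ll\sigma$ be the distance between them, so that $|\xi_k-\xi_{k'}|\asymp Tr$. For $H\in\fa$ with $|H|\le1$, and for $|t|\le1$, put
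\begin{align*}
\Phi(t)=\int_Gu_k\overline{u_{k'}}\;\pi(e^{tH})\Psi.
\end{align*}
If $Tr\ge Q(R+1/\delta)$, then $\Phi(t)$ is negligible for all such $t$, by Lemma \ref{loclem} and integration by parts in the direction $\xi_k-\xi_{k'}$.

Otherwise $r\le2Q\delta$ or $r\le2QR\delta^2$, and in either case $1+r^2/\delta^2\ll Q^2R\sigma$. With $h=k^{-1}k'$ and $\gamma(t)=e^{-tH}k^{-1}e^{tH}$, invariance of Haar measure gives
\begin{align*}
\Phi(t)=\int_G\pi(e^{-tH})(u\overline{u_h})\cdot\pi(\gamma(t))\Psi.
\end{align*}
We have $\langle\nu-\xi_h,H\rangle\ll Tr^2$ and $\dist(H,\fa_h)\ll r$. So by Lemma \ref{loclem}, the $n$-th derivative in $t$ of the first factor is $O(T^6(1+r^2/\delta^2)^n)$. All derivatives of $\gamma$ of positive order are $O(\sigma)$, so the $n$-th derivative of the second factor is $O(T^C(R\sigma)^n)$. Hence $\Phi^{(J)}(t)\ll T^{C+6}(Q\ell)^{-J}$. The lemma follows from Taylor's theorem and the vanishing moments of $\omega$.
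\end{proof}

We next replace the condition $h\in\cC$ by a weight that depends only on the two flats. Let $p_j(g)=gE_jg^{-1}$, which is invariant under right translation by $e^\fa$. For $g$ in a fixed compact set and $h\in K$, we have $|p_j(g)-p_j(gh)|\asymp d_j(h)$. So we can choose $W_j\ge0$ in $C_c^\infty(M_3(\R))$ such that
\begin{align*}
w(g,g')=\prod_{j=1}^3W_j\Big(\frac{p_j(g)-p_j(g')}{D_j}\Big)
\end{align*}
satisfies $w(g,gh)=1$ for $g\in\Omega$ and $h\in\cC$. Each $W_j$ is one of two fixed functions, and it vanishes near $0$ unless $D_j=Q\delta$. By Fourier inversion,
\begin{align*}
w(g,g')=\int e_t(g)\overline{e_t(g')}\,\widehat W(t)\,dt,\qquad e_t(g)=\exp\Big(i\sum_j\frac{\langle t_j,p_j(g)\rangle}{D_j}\Big),
\end{align*}
where $\widehat W$ is a Schwartz function of $t=(t_1,t_2,t_3)\in M_3(\R)^3$. Put $\rho_t=P(\rho e_t)\in L^2(G/K)$. As $\rho\ge0$, we have
\begin{align*}
I\le\int_K\int_G\rho(g)\rho(gh)w(g,gh)\,dg\,dh=\int\|\rho_t\|_2^2\,\widehat W(t)\,dt.
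\end{align*}
Take a real function $m$ as in section \ref{sphsec} with $m(s)=1+O(|s|^J)$, and let $B=Q^2/\sigma$. The last integral equals $I_{\rm low}+I_{\rm high}$, where
\begin{align*}
I_{\rm low}=\int\langle m(\cD/B)\rho_t,\rho_t\rangle\,\widehat W(t)\,dt,\qquad I_{\rm high}=\int\langle(1-m(\cD/B))\rho_t,\rho_t\rangle\,\widehat W(t)\,dt.
\end{align*}
These account for the first and second terms of (\ref{ibound}) respectively.

\section{Proof of Proposition \ref{prop}: The high frequencies}

The range $|t|>Q$ contributes negligibly to $I_{\rm high}$. So does the spectrum $\cD<B/Q=Q/\sigma$, where the multiplier is $O(Q^{-J})$. For $|t|\le Q$, the derivatives of order $n$ of $e_t$ on compact sets are $O((Q/\eta)^n)=O(\sigma^{-n})$.

Suppose first that $\sigma=\delta$. Then $|\xi_k-\xi_{k'}|\ll1/\delta$ for $k,k'$ in the support of $\psi$. By Lemma \ref{loclem}, the derivatives of order $n$ of $\rho e_t$ are $O(T^6\delta^{-n})$. So the part of $\rho_t$ with $\cD\ge Q/\delta$ is negligible, and so is $I_{\rm high}$.

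For any $\sigma$, the derivatives of order $n$ of $\rho e_t$ are $O(T^{8+n})$, so the part of $\rho_t$ with $\cD>T^2$ is negligible. Let $Q/\sigma\le R\le T^2$, and let $\Phi$ be the spectral projection of $\rho_t$ to $R\le\cD<2R$. By Bernstein's inequality, Lemma \ref{avglem} applies to $\Psi=e_t\overline\Phi$. Since $\cA_R$ commutes with multiplication by $e_t$, we have up to negligible errors
\begin{align*}
\|\Phi\|_2^2=\int_G\rho\,e_t\overline\Phi=\int_G\rho\,e_t\,\overline{\cA_R\Phi}\ll\|\rho\|_2\,\|\cA_R\Phi\|_2.
\end{align*}
Expand $\|\cA_R\Phi\|_2^2$ by (\ref{planch}), and apply Lemma \ref{flatlem} to the convolution of $\omega(H)$ with $\omega(-H)$. This gives
\begin{align*}
\|\cA_R\Phi\|_2^2\lesssim(1+\ell R)^{-2}\|\Phi\|_2^2\lesssim\sigma^2\|\Phi\|_2^2.
\end{align*}
Hence $\|\Phi\|_2^2\lesssim\sigma^2\Lambda$, by (\ref{rhonorm}). Summing over dyadic values of $R$ and integrating over $t$, we obtain $|I_{\rm high}|\lesssim\sigma^2\Lambda$.

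\section{Proof of Proposition \ref{prop}: The low frequencies}

Let $\cK$ be the bi-$K$-invariant kernel of $m(\cD/B)$. Undoing the Fourier inversion, we have
\begin{align*}
I_{\rm low}=\int_G\int_G\rho(g)\rho(g')\,w(g,g')\,\cK(g^{-1}g')\,dg\,dg'.
\end{align*}
The derivatives of order $n$ of $w(g,g')\cK(g^{-1}g')$ are $O(B^{5+n})$ on compact sets. We apply Lemma \ref{avglem} in each variable with $R=B$, so that $\ell=Q^{-5}$. The weight $w$ is unaffected by this averaging. By the size and support of $\cK$ we get, up to a negligible error,
\begin{align}
\label{ilow} |I_{\rm low}|\lesssim\|\rho\|_1^2\,B^5\sup V(g,g').
\end{align}
Here the supremum is over $g,g'\in\Omega$ with $w(g,g')\ne0$, and $V(g,g')$ is the measure of the set of bounded pairs $(H,H')\in\fa^2$ such that $e^{-H}g^{-1}g'e^{H'}$ is within $O(1/B)$ of $K$.

If this set is not empty, we may translate $g$ and $g'$ by bounded elements of $e^\fa$ and suppose that $g^{-1}g'=k+O(1/B)$ with $k\in K$. Since $w(g,g')\ne0$ and $1/B\le\eta/Q^3$, we have
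\begin{align}
\label{dk} d_j(k)+Q\delta\asymp D_j.
\end{align}
In particular $d_j(k)\ll c_0$, so $|k_{jj}|\ge\frac12$ if $c_0$ is small enough. For a pair $(H,H')$ in our set, the matrix $e^{-H}ke^{H'}$ is orthogonal up to $O(1/B)$. This means that $ke^{2H'}-e^{2H}k=O(1/B)$, or
\begin{align*}
|k_{ij}|\,|H_j'-H_i|\ll1/B\qquad\text{for all }i,j.
\end{align*}
The case $i=j$ gives $H'=H+O(1/B)$. The other cases then give $\kappa_{ij}|H_i-H_j|\ll1/B$, where $\kappa_{ij}=\max(|k_{ij}|,|k_{ji}|)$.

Let $\kappa\ge\kappa'$ be the two largest of $\kappa_{12},\kappa_{13},\kappa_{23}$. Since $d_j(k)\asymp\max_{i\ne j}\kappa_{ij}$, it follows from (\ref{dk}) that $\kappa+Q\delta\gg\theta$ and $\kappa'+Q\delta\gg\eta$. Any two of the three differences $H_i-H_j$ are coordinates on $\fa$, and $BQ\delta\le Q^3$. Therefore
\begin{align*}
V(g,g')\ll\frac1{B^2}\min\Big(1,\frac1{B\kappa}\Big)\min\Big(1,\frac1{B\kappa'}\Big)\lesssim\frac1{B^4\theta\eta}.
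\end{align*}
Inserting this and (\ref{rhonorm}) into (\ref{ilow}) gives
\begin{align*}
|I_{\rm low}|\lesssim\frac B{\theta\eta\Lambda^2}\lesssim\frac1{\sigma\theta\eta\Lambda^2}.
\end{align*}
This establishes (\ref{ibound}), and with it Proposition \ref{prop} and Theorem \ref{main}.

\end{document}
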